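# Unconditional convergence of the immersed boundary method for an elastic membrane in three-dimensional Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Peskin's immersed boundary method converges for a closed elastic membrane moving in a three-dimensional Stokes fluid. The scheme uses a staggered grid of size $h$, a regularized delta function of width proportional to $h$, and a semi-implicit Euler step $\tau$. As long as the exact solution is smooth, the $H^1$ error of the membrane is $O(\tau+h^{1/2})$, with no relation between $\tau$ and $h$. We split the error by means of a time-discrete problem. The spatial part is estimated through a corrected relative energy, which requires no Lipschitz bound on the computed membrane.

## 1. Introduction

A closed elastic membrane in a viscous fluid at zero Reynolds number obeys

$$-\Delta u+\nabla p=\int_\Sigma \mathcal F(X)\,\delta(x-X(s,t))\,ds,\qquad \nabla\cdot u=0,\tag{1.1}$$

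$$\partial_tX=u(X,t).\tag{1.2}$$

Here $u$ and $p$ are the velocity and pressure, $\Sigma\subset\mathbb R^3$ is a smooth closed connected reference surface, and $X(\cdot,t):\Sigma\to\mathbb R^3$ is the position of the membrane. The elastic force is defined by

$$\int_\Sigma\mathcal F(X)\cdot\psi=-\mathcal W'(X)\psi,\qquad \mathcal W(X)=\int_\Sigma W(s,\nabla_\Sigma X)\,ds .$$

The Hookean law $W=\frac12|\nabla_\Sigma X|^2$ gives $\mathcal F(X)=\Delta_\Sigma X$. We work in $\Omega=(\mathbb R/2\pi\mathbb Z)^3$ for $t\in[0,T]$, with

$$\int_\Omega u=0,\qquad X(\cdot,0)=X_0.\tag{1.3}$$

This is the three-dimensional Peskin problem. For its well-posedness see [7], and see [12, 16] for two dimensions.

The immersed boundary method [18] replaces $\delta$ by a kernel a few cells wide and solves the fluid equations on a fixed grid. It has been used since the 1970s, but its convergence theory is limited.

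Mori [15] proved convergence of the velocity for a prescribed force on a fixed curve, and treated a small-amplitude dynamic model. Further stationary results are due to Liu and Mori [13] and to Saito and Sugitani [19]. Tong [20] studied a two-dimensional problem that is regularized but not discretized, assuming either a priori bounds or a frequency cut-off. Milewski and Peskin [14] proved convergence for a particle whose kernel has a fixed width, and describe the fully coupled problem of codimension one as unresolved. The recent convergence theorem in [4] concerns a cut finite element method instead. We know of no convergence theorem for the immersed boundary method with a moving membrane in three dimensions.

Since $\nabla u$ jumps across the membrane, the consistency error in the energy norm is of order $h^{1/2}$. With marker spacing $\sigma\sim h$, an inverse inequality therefore gives the position error $e$ at best the bound

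$$\|\nabla e\|_{L^\infty}\le C\sigma^{-1}\|e\|_{H^1}\le Ch^{-1}(\tau+h^{1/2}),\tag{1.4}$$

which is useless for every $\tau$. Moreover, an $H^1$ error of size $E$ allows a patch of area $E^2$ to be crushed into one fluid cell. The load on that patch has discrete $H^{-1}$ norm $E^2h^{-1/2}$. This leads to an inequality of the type $y'\le C(1+y^2)$ for $y=E^2/h$, which is helpful only for short times and for $\tau=O(h^{1/2})$.

We remove both restrictions. For the time step we use the error splitting of Li and Sun [11]: the scheme is compared with a time-discrete problem whose solution is regular uniformly in $\tau$. For the crushed patches we add a small functional to the relative energy. Its derivative moves the load off these patches and spreads it over logarithmically many scales.

The relative energy method goes back to Dafermos [2]. The idea of moving the kink of the comparison velocity to the perturbed interface is taken from Fischer and Hensel [5]. The use of maximal functions to isolate a Lipschitz part of the error follows [1, 8].

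Section 2 states the scheme and the theorem. Sections 3 and 4 estimate the temporal and spatial errors, and Section 5 concludes.

## 2. The immersed boundary scheme and the main result

We write $\|\cdot\|_r$ for the norm of $H^r=H^r(\Sigma)$ and $d(s,s')$ for geodesic distance. Distances between points of the fluid are taken in $\Omega$.

We assume that $W(s,A)$ is smooth on $\Sigma\times\mathbb R^{3\times3}$, with

$$c|B|^2\le D_A^2W[B,B]\le C|B|^2,\qquad |D_A^3W|\le C.\tag{2.1}$$

We also assume that (1.1)–(1.3) has a solution such that

$$X\in C^\infty(\Sigma\times[0,T]),\qquad X(\cdot,t)\text{ embeds }\Sigma\text{ in }\Omega.\tag{2.2}$$

The membrane then separates $\Omega$ into a connected interior $\Omega^+$ and a connected exterior $\Omega^-$.

**Membrane mesh.** Take a shape-regular, quasi-uniform triangulation of size $\sigma$ with vertices $s_j\in\Sigma$. Let $S_\sigma$ be the space of vector-valued piecewise linear functions, lifted to $\Sigma$ by the closest point map. Let $b_j$ be the hat functions, $\omega_j=\int_\Sigma b_j$, and $\Pi$ the nodal interpolant. Set

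$$\mathcal W_\sigma(\psi)=\sum_\triangle|\triangle|\,W(s_\triangle,\nabla_\triangle\psi),$$

where $s_\triangle$ is the lifted barycentre of the flat triangle $\triangle$. The gradients and area elements on $\triangle$ and on its lift differ by a relative error $O(\sigma)$ [3].

For an arbitrary fixed $\gamma\ge1$ we assume

$$h^\gamma\le\sigma\le\gamma h.\tag{2.3}$$

This includes the customary choice $\sigma\approx h/2$. The discrete Sobolev inequality then reads

$$\|\psi\|_{L^\infty}\le C|\log h|^{1/2}\|\psi\|_1,\qquad\psi\in S_\sigma.\tag{2.4}$$

**Fluid grid.** Divide $\Omega$ into cubes of side $h$. A grid velocity $z$ has its component $z_\alpha$ at the centres of the faces normal to the $\alpha$-th axis, and pressures lie at cell centres. The centred differences $\partial^h_\beta$ of step $h$ define $\nabla_h$ and $\Delta_h$. Grid inner products carry the weight $h^3$, and $|z|_h^2=(\nabla_hz,\nabla_hz)$. Let $\mathcal V_h$ be the space of grid velocities with zero mean and $\nabla_h\cdot z=0$.

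Let $\varphi$ be even, Lipschitz and compactly supported, with

$$\sum_{m\in\mathbb Z}\varphi(r-m)=1,\qquad\sum_{m\in\mathbb Z}(r-m)\varphi(r-m)=0 .$$

Peskin's four-point function is an example. Put

$$\delta_h(x)=h^{-3}\prod_\alpha\varphi(x_\alpha/h),\qquad (I_hz)_\alpha(x)=h^3\sum_a z_\alpha(a)\delta_h(x-a).$$

**The scheme.** Let $t_n=n\tau$, $\tau=T/N$, and $D_\tau f^{n+1}=(f^{n+1}-f^n)/\tau$. Starting from $X_h^0=\Pi X_0$, find $X_h^{n+1}=\sum_jX_j^{n+1}b_j$, $u_h^{n+1}\in\mathcal V_h$ and $p_h^{n+1}$ such that

$$-\Delta_hu_h^{n+1}+\nabla_hp_h^{n+1}=-\sum_j\frac{\partial\mathcal W_\sigma}{\partial X_j}(X_h^{n+1})\,\delta_h(\cdot-X_j^n),\tag{2.5}$$

$$D_\tau X_j^{n+1}=(I_hu_h^{n+1})(X_j^n).\tag{2.6}$$

The lagged spreading and interpolation are as in [17]. For the Hookean law the system is linear.

With $J^nz=\sum_j(I_hz)(X_j^n)b_j$, the scheme is equivalent to

$$(\nabla_hu_h^{n+1},\nabla_hz)+\mathcal W_\sigma'(X_h^{n+1})J^nz=0\quad\forall z\in\mathcal V_h,\qquad D_\tau X_h^{n+1}=J^nu_h^{n+1}.\tag{2.7}$$

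Thus $u_h^{n+1}$ minimizes the strongly convex function $\frac12|z|_h^2+\tau^{-1}\mathcal W_\sigma(X_h^n+\tau J^nz)$ on $\mathcal V_h$. The scheme is therefore uniquely solvable, up to a constant in the pressure.

Below, $C$ and $c$ are positive constants independent of $n,h,\sigma,\tau$.

**Theorem 2.1.** *Assume (2.1)–(2.3). There are $h_0,\tau_0>0$ such that, for all $h<h_0$ and $\tau<\tau_0$,*

$$\max_n\|X_h^n-X(t_n)\|_{H^1(\Sigma)}+\Big(\sum_{n=1}^N\tau\|I_hu_h^n-u(t_n)\|_{L^6(\Omega)}^2\Big)^{1/2}\le C(\tau+h^{1/2}),$$

$$\max_{n,j}|X_j^n-X(s_j,t_n)|\le C\big(\tau+|h\log h|^{1/2}\big).$$

The proof rests on the decomposition

$$X_h^n-X(t_n)=(X_h^n-\Pi X^n)+(\Pi X^n-X^n)+(X^n-X(t_n)),$$

where $X^n$ solves the time-discrete system of the next section.

## 3. Error estimates for the time-discrete system

Given an embedding $Y$ and a density $Z$ with $\int_\Sigma Z=0$, let $(z,q)$ be the solution with zero means of

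$$(\nabla z-qI,\nabla v)=\int_\Sigma Z\cdot v\circ Y\quad\forall v\in H^1(\Omega)^3,\qquad\nabla\cdot z=0.\tag{3.1}$$

Set $K[Y]Z=z\circ Y$. The time-discrete system is

$$D_\tau X^{n+1}=K[X^n]F^{n+1},\qquad F^n=\mathcal F(X^n),\qquad X^0=X_0.\tag{3.2}$$

Let $(u^{n+1},p^{n+1})$ solve (3.1) with $Y=X^n$ and $Z=F^{n+1}$. Let $\Omega_n^\pm$ be the two sides of $X^n(\Sigma)$.

**Theorem 3.1.** *There are $\tau_0,\lambda>0$ such that, for $\tau<\tau_0$, (3.2) has a solution satisfying*

$$\|X^n\|_{13/2}+\|D_\tau X^{n+1}\|_6+\|u^{n+1}\|_{H^6(\Omega_n^\pm)}+\|p^{n+1}\|_{H^5(\Omega_n^\pm)}\le C,\tag{3.3}$$

$$|X^n(s)-X^n(s')|\ge\lambda d(s,s'),\tag{3.4}$$

$$\|X^n-X(t_n)\|_6+\|u^n-u(t_n)\|_{L^6(\Omega)}\le C\tau.\tag{3.5}$$

*Proof.* **Dependence on the surface.** Fix $t$, and let $Y$ be close to $X(t)$ in $H^{11/2}$. By the trace theorem there is a diffeomorphism $\Phi$ of $\Omega$ with

$$\Phi\circ X(t)=Y,\qquad\|\Phi-\mathrm{id}\|_{H^6}\le C\|Y-X(t)\|_{11/2}.$$

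Pulling (3.1) back by $\Phi$ gives a transmission problem on the two sides $\Omega^\pm$ of $X(t)(\Sigma)$. Its coefficients are $\operatorname{cof}\nabla\Phi$ and $\det\nabla\Phi\,(\nabla\Phi^T\nabla\Phi)^{-1}$.

Consider its operator on pairs in $(H^1(\Omega)\cap H^6(\Omega^\pm))\times H^5(\Omega^\pm)$, modulo constants. It produces a bulk force in $H^4(\Omega^\pm)$, a divergence in $H^5(\Omega^\pm)$ and a surface force in $H^{9/2}$. The total force and the integral of the divergence vanish.

For $\Phi=\mathrm{id}$ the operator is an isomorphism onto such data, by standard regularity for the Stokes transmission problem across a smooth surface. Since $H^5(\Omega^\pm)$ is an algebra, the operator changes in norm by at most $C\|\Phi-\mathrm{id}\|_{H^6}$. Hence, if $(z_0,q_0)$ is the solution for $Y=X(t)$, a Neumann series and the normalization of the means give

$$\begin{aligned}&\|z\circ\Phi-z_0\|_{H^6(\Omega^\pm)}+\|q\circ\Phi-q_0\|_{H^5(\Omega^\pm)}+\|(K[Y]-K[X(t)])Z\|_{11/2}\\&\qquad\le C\|Y-X(t)\|_{11/2}\|Z\|_{9/2},\end{aligned}\tag{3.6}$$

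uniformly in $t$.

**The linear step.** The Stokes single layer operator $K_t=K[X(t)]$ is a pseudodifferential operator of order $-1$ (see [10]). Its principal symbol is a positive multiple of the positive definite matrix

$$(2I-\hat\xi\otimes\hat\xi-\nu\otimes\nu)/|\xi|,$$

where $\nu$ is the unit normal, $\xi$ is tangent to the membrane and $\hat\xi=\xi/|\xi|$. By (2.1), $L_t=\mathcal F'(X(t))$ is symmetric, nonpositive and elliptic of order two.

With $\mathsf D=(I-\Delta_\Sigma)^{1/2}$, define

$$(\theta,\psi)_t=\int_\Sigma(I-L_t)\mathsf D^5\theta\cdot\mathsf D^5\psi .$$

The corresponding norm $|\cdot|_t$ is equivalent to $\|\cdot\|_6$ and is Lipschitz in $t$. The operator $L_tK_tL_t$ has a positive definite principal symbol, so Gårding's inequality gives

$$-(K_tL_t\theta,\theta)_t\ge c\|\theta\|_{13/2}^2-C\|\theta\|_6^2 .$$

For small $\tau$, the Lax–Milgram lemma therefore solves $\theta-\tau K_tL_t\theta=\theta_0+\tau f$ in $H^{13/2}$, with

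$$|\theta|_t^2+c\tau\|\theta\|_{13/2}^2\le(1+C\tau)|\theta_0|_t^2+C\tau\|f\|_{11/2}^2.\tag{3.7}$$

**Induction.** Put $\theta^n=X^n-X(t_n)$ and $t=t_{n+1}$. Suppose that $\|\theta^m\|_6\le\tau^{7/8}$ for $m\le n$. Equation (3.2) reads

$$\theta^{n+1}-\tau K_tL_t\theta^{n+1}=\theta^n+\tau f(\theta^{n+1}),$$

where

$$\begin{aligned}f(\theta)={}&(K[X^n]-K_t)\mathcal F(X(t)+\theta)+K_t\big(\mathcal F(X(t)+\theta)-\mathcal F(X(t))-L_t\theta\big)\\&+\partial_tX(t)-\tau^{-1}\big(X(t)-X(t_n)\big).\end{aligned}$$

The map $\mathcal F:H^{13/2}\to H^{9/2}$ is smooth. By (3.6),

$$\|f(0)\|_{11/2}\le C(\|\theta^n\|_6+\tau),$$

and $f$ is $C\tau^{1/4}$-Lipschitz from the ball $\|\theta\|_{13/2}\le\tau^{1/4}$ into $H^{11/2}$.

By (3.7), the associated fixed point map is a contraction on this ball, and its values have norm at most $C\tau^{3/8}$. This yields $\theta^{n+1}$ for small $\tau$. Applying (3.7) again and absorbing the term $C\tau^{3/2}\|\theta^{n+1}\|_{13/2}^2$ gives

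$$|\theta^{n+1}|_{t_{n+1}}^2\le(1+C\tau)|\theta^n|_{t_n}^2+C\tau^3 .$$

Hence $\|\theta^{n+1}\|_6\le C\tau\le\tau^{7/8}$, which closes the induction.

The assertions about $X^n$ follow. Those about $u^n$ and $p^n$ follow from (3.6). For the $L^6$ estimate we also use that $u^n$ is uniformly Lipschitz and that $\|\Phi-\mathrm{id}\|_{L^\infty}\le C\tau$. ∎

## 4. Error estimates for the fully discrete system

Let $e^n=X_h^n-\Pi X^n$. We prove by induction that

$$\|e^n\|_1^2\le\Lambda h\tag{4.1}$$

for a constant $\Lambda\ge1$ chosen at the end. The splitting makes this possible: an error containing a term of size $\tau$ could satisfy (4.1) only for $\tau=O(h^{1/2})$.

**Convention.** The constants $C$ do not depend on $\Lambda$, but the threshold for "$h$ small" may.

Until Theorem 4.1, fix $n$, assume (4.1), and write

$$X=X^n,\quad x_j=X_j^n,\quad e=e^n,\quad J=J^n,\quad E=\|e\|_1,\quad\varepsilon=E^2+h,$$

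$$F=F^{n+1},\quad(u,p)=(u^{n+1},p^{n+1}),\quad U=D_\tau X^{n+1}=u\circ X,\quad\Omega^\pm=\Omega_n^\pm.$$

We need three operators.

First, for $\ell\le1$, let $P_\ell$ be the orthogonal projection onto the eigenfunctions of $-\Delta_\Sigma$ with eigenvalue at most $\ell^{-2}$. The Sobolev interpolation inequalities give

$$\|P_\ell f\|_{L^\infty}\le C\ell^{r-1}\|f\|_r\quad(r=0,\tfrac12),\qquad\|\nabla P_\ell f\|_{L^\infty}\le C\ell^{-1}\|f\|_1.\tag{4.2}$$

The case $r=0$ and $P_\ell=P_\ell P_\ell^*$ show that the kernel satisfies $|P_\ell(s,s')|\le C\ell^{-2}$.

Second, $I_h$ reproduces affine functions. The function $\varphi_1(r)=\sum_{m\ge0}\varphi'(r-\frac12-m)$ is bounded and compactly supported, and $\varphi'(r)=\varphi_1(r+\frac12)-\varphi_1(r-\frac12)$. Summation by parts gives

$$\partial_\beta(I_hz)_\alpha(x)=\sum_a(\partial_\beta^hz_\alpha)(a)\,\kappa_\beta\big((x-a)/h\big).\tag{4.3}$$

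Here $\kappa_\beta$ is bounded and compactly supported, its integer translates sum to one, and its integral is one. In particular, $\|I_hz\|_{H^1}\le C|z|_h$ on $\mathcal V_h$.

Third, define $Q_hv$ by averaging $v$ over cubes of side $h$ and then taking the face means of the normal components. This operator preserves means and affine functions, and it maps divergence-free fields to discretely divergence-free ones. Moreover, $\partial_\beta^h(Q_hv)_\alpha(a)$ is an average of $\partial_\beta v_\alpha$ over $B(a,Ch)$, with a weight bounded by $Ch^{-3}$.

Fix $c_0\ge\gamma$ so that $(I_hQ_hv)(x)$ depends only on the values of $v$ in $B(x,c_0h)$.

### A Lipschitz domain containing all markers

Let $\mu>0$ be a small constant, to be fixed in terms of the bounds in Theorem 3.1 and the mesh regularity. Put

$$\eta=P_{\sqrt\varepsilon/\mu}\,e,\qquad Y=X+\eta.$$

Then

$$\|\eta\|_1\le CE,\qquad\|\nabla\eta\|_{L^\infty}\le C\mu,\qquad\|\eta\|_{L^\infty}\le C\varepsilon^{1/4},\qquad\|e-\eta\|_0\le C\varepsilon/\mu.$$

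Use tubular coordinates $X(s)+r\nu(s)$, $|r|<3r_0$, with $\nu$ the outer normal and $r_0$ uniform. Let $\chi_0$ be a cut-off equal to one for $|r|\le r_0$ and to zero for $|r|\ge2r_0$. Define

$$\Phi(X(s)+r\nu(s))=X(s)+r\nu(s)+\chi_0(r)\eta(s),$$

and let $\Phi$ be the identity elsewhere. Then $\Phi\circ X=Y$ and $\|\Phi-\mathrm{id}\|_{H^1}\le CE$.

With $\delta_j=|(e-\eta)(s_j)|=|x_j-Y(s_j)|$, set

$$\rho(s)=\max_j\{4(\delta_j+c_0h)-\mu d(s,s_j)\}.$$

This function is $\mu$-Lipschitz. By (2.4) and (4.1), $h\le\rho\le Ch^{1/5}$ for small $h$.

Define $\Phi_1$ like $\Phi$, with $\rho\nu$ in place of $\eta$, and put

$$D=\Phi(\Phi_1(\Omega^+)),\qquad O=\Phi(\Phi_1(\Omega^-)).$$

For small $h$, the gradients of $\Phi$ and $\Phi_1$ differ from $I$ by at most $C\mu$, with $C$ independent of $\mu$.

We now fix $\mu<\lambda/2$ so small that $\Phi^{\pm1}$ are $2$-Lipschitz and the following holds:

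$$\begin{gathered}\text{every }f\in L^2(O)\text{ with zero mean equals }\nabla\cdot b\\\text{for some }b\in H_0^1(O)^3\text{ with }\|b\|_{H^1}\le C\|f\|_{L^2}.\end{gathered}\tag{4.4}$$

On $\Omega^-$ this is Bogovskii's theorem [6, Chapter III]. After pull-back by $\Psi=\Phi\circ\Phi_1$, the divergence becomes $b\mapsto\operatorname{cof}\nabla\Psi:\nabla b$. This operator has values of zero mean and differs from the divergence by $O(\mu)$ in norm, so (4.4) follows by a Neumann series. The same perturbation argument and the compactness of $[0,T]$ make the constants uniform in $n$. From now on $C$ may depend on $\mu$.

**Lemma 4.1.** *For small $h$, every ball $B(x_j,c_0h)$ lies in $D$, and $\int_\Sigma\rho\le C\varepsilon$.*

*Proof.* Let $y\in B(x_j,c_0h)$ and $l=\delta_j+c_0h$. Then $|\Phi^{-1}y-X(s_j)|\le2l$. The tubular coordinates $(s,r)$ of $\Phi^{-1}y$ therefore satisfy $|r|\le2l$ and $d(s,s_j)\le4l/\lambda$. Hence $\rho(s)\ge4l-4\mu l/\lambda>r$, which means $y\in D$.

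For the integral, let $\mathcal M$ be the Hardy–Littlewood maximal operator on $\Sigma$, and put $g=|\nabla e|^2+|\nabla\eta|^2$. Fix $s$, let $j$ attain the maximum defining $\rho(s)$, and set $R=4(\delta_j+c_0h)/\mu$. The ball $B=B(s,2R)$ contains $B(s_j,R)$, and

$$\delta_j\le\frac1{|B|}\int_B|e-\eta|+C\int_B\frac{|\nabla(e-\eta)|}{d(\cdot,s_j)} .$$

In the last integral, use the inverse inequality for $e$ and the bound on $\nabla\eta$ within distance $\sigma$ of $s_j$. Use Cauchy–Schwarz elsewhere. This gives

$$\delta_j\le C\mathcal M(e-\eta)(s)+Ch+CR\big(|\log h|\,\mathcal Mg(s)\big)^{1/2}.$$

If $\mathcal Mg(s)\le c/|\log h|$ with $c$ small, the last term can be absorbed, and

$$\rho(s)\le C\mathcal M(e-\eta)(s)+Ch.$$

By the weak $(1,1)$ inequality, the remaining points form a set of measure at most $C|\log h|E^2$. Therefore

$$\int_\Sigma\rho\le C\big(\|e-\eta\|_0+h+h^{1/5}|\log h|E^2\big)\le C\varepsilon.\qquad∎$$

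### The comparison velocity

**Lemma 4.2.** *For small $h$ there is $v_h\in\mathcal V_h$ such that*

$$\|Jv_h-\Pi U\|_1+\|I_hv_h-u\|_{L^6(\Omega)}\le C\varepsilon^{1/2},\tag{4.5}$$

$$\Big|(\nabla_hv_h,\nabla_hz)-\int_\Sigma F\cdot(I_hz)\circ Y\Big|\le C\varepsilon^{1/2}|z|_h\qquad\forall z\in\mathcal V_h.\tag{4.6}$$

*Proof.* **Construction.** Extend $u|_{\Omega^+}$ to $\tilde u\in H^6(\Omega)$. Subtract from $\tilde u$ the field

$$\chi_0(r)\,\nu\,\mathcal J^{-1}\int_0^r\mathcal J\,\nabla\cdot\tilde u\,dr',$$

where $\mathcal J$ is the volume density in tubular coordinates. The result $u^+$ is bounded in $W^{2,\infty}(\Omega)$ and equals $u$ in $\Omega^+$. It is divergence-free in $\Omega^+\cup\{|r|<r_0\}$, which contains $D$.

Outside $\Omega^+$, put $\vartheta=\min\{1,(2-r/\rho(s))_+\}$ in the tubular neighbourhood and $\vartheta=0$ beyond it. In $\Omega^+$ put $\vartheta=1$. Let

$$u_1=u+\vartheta(u^+-u).$$

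Since $|u^+-u|\le Cr$, the difference $u_1-u$ is uniformly Lipschitz. It is supported in $\{0\le r\le2\rho\}$, so Lemma 4.1 gives $\|u_1-u\|_{H^1}^2\le C\varepsilon$.

Now set

$$v_1=u_1\circ\Phi^{-1}+u^+-u^+\circ\Phi^{-1},\qquad A=(\nabla u)\circ\Phi^{-1},\qquad q=p\circ\Phi^{-1}.$$

Then $v_1=u^+$ in $D$, and

$$\|v_1-u\|_{L^2}+\|\nabla v_1-A\|_{L^2}\le C\varepsilon^{1/2}.$$

As $\operatorname{tr}A=0$, we have $\|\nabla\cdot v_1\|_{L^2}\le C\varepsilon^{1/2}$. This divergence vanishes in $D$ and so has zero mean in $O$. Remove it by (4.4), and then subtract the mean of the resulting field. We obtain a divergence-free $v$ of zero mean and a constant vector $k$ with

$$v=u^+-k\ \text{ in }D,\qquad |k|+\|\nabla v-A\|_{L^2}\le C\varepsilon^{1/2}.\tag{4.7}$$

Take $v_h=Q_hv$.

**Consistency.** Let $V=I_hz$. Test (3.1) with $V\circ\Phi$ and change variables. Since $\nabla u$ and $p$ are bounded,

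$$\Big|\int_\Sigma F\cdot V\circ Y-(A-qI,\nabla V)\Big|\le CE|z|_h.$$

By (4.3), $(A-qI,\nabla V)$ is the grid inner product of $\nabla_hz$ with local averages of $A-qI$. Likewise, $\nabla_hv_h$ consists of local averages of $\nabla v$. All these averages are supported in balls $B_a=B(a,Ch)$.

The diagonal entries of $\nabla_hz$ lie at cell centres and sum to zero there. In those entries we may therefore subtract from $q$ its mean over $B_a$. The two inner products thus differ by at most

$$C|z|_h\Big(\|\nabla v-A\|_{L^2}^2+h^3\sum_a\big(\operatorname{osc}_{B_a}A+\operatorname{osc}_{B_a}q\big)^2\Big)^{1/2}.$$

The oscillations are $O(1)$ on the $O(h^{-2})$ balls meeting $Y(\Sigma)$, and $O(h)$ on the others. This proves (4.6).

The same estimate and (4.3) give $\|\nabla I_hv_h-A\|_{L^2}\le C\varepsilon^{1/2}$. Hence $\|I_hv_h-u\circ\Phi^{-1}\|_{H^1}\le C\varepsilon^{1/2}$. Since $u$ is Lipschitz and $\|\Phi-\mathrm{id}\|_{L^6}\le CE$, the $L^6$ bound in (4.5) follows.

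**The markers.** Let $\Xi=I_hQ_hu^+-u^+$, so that $\|\Xi\|_{W^{1,\infty}}\le Ch$. By Lemma 4.1 and (4.7), the nodal values of $Jv_h-\Pi U$ are

$$\Xi(x_j)+u^+(X(s_j)+e_j)-u^+(X(s_j))-k,\qquad e_j=e(s_j).$$

They are bounded by $C(h+|e_j|+|k|)$. Their difference along an edge $jj'$ is bounded by $C(h\sigma+|e_j-e_{j'}|+\sigma|e_j|)$. Summing the squares over nodes and edges completes the proof of (4.5). ∎

### Moving the load from the markers to $Y$

For $z\in\mathcal V_h$ and $V=I_hz$, define

$$o_j=\sup_{s\in\operatorname{supp}b_j}|V(x_j)-V(Y(s))|.$$

**Lemma 4.3.** *For small $h$,*

$$\sum_j\omega_jo_j\le C\Lambda^{1/2}\varepsilon^{1/2}|z|_h.\tag{4.8}$$

*Let $\mathcal I$ be a set of nodes. Suppose there is a map $Y'$ with $|Y'(s)-Y'(s')|\ge\frac\lambda2d(s,s')$ and $|x_j-Y'(s_j)|\le2h^{1/2}$ for all $j\in\mathcal I$. Then*

$$\sum_{j\in\mathcal I}\omega_jo_j\le C\varepsilon^{1/2}|z|_h.\tag{4.9}$$

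*Proof.* Put $V^*(x)=\|\nabla V\|_{L^\infty(B(x,2h))}$. By (4.3), $\|V^*\|_{L^2}\le C|z|_h$.

Write $y_j=Y(s_j)$ and $\rho_j=\rho(s_j)$. Choose $B_j=B(y_j,C\rho_j)$ to contain the $h$-neighbourhoods of $x_j$ and of $Y(\operatorname{supp}b_j)$. Compare $V$ with its mean over $B_j$ by the Riesz potential estimate. Replacing $|\nabla V|$ by $V^*$ removes the singularity within distance $h$ of the pole, and gives

$$o_j\le C\int_{B_j}V^*(x)\big[(|x-x_j|+h)^{-2}+(|x-y_j|+h)^{-2}\big]\,dx .$$

In three dimensions,

$$\int_{\mathbb R^3}(|x-a|+h)^{-2}(|x-a'|+h)^{-2}dx\le C(|a-a'|+h)^{-1}.$$

If $B_j$ meets $B_{j'}$ and $\rho_{j'}\le\rho_j$, then $d(s_j,s_{j'})\le C\rho_j$. Cauchy–Schwarz therefore gives, for any set $\mathcal A$ of nodes,

$$\sum_{j\in\mathcal A}\omega_jo_j\le C\big(\Gamma_x(\mathcal A)+\Gamma_y(\mathcal A)\big)^{1/2}|z|_h,\qquad\Gamma_x(\mathcal A)=\sum_{\substack{j,j'\in\mathcal A\\ d(s_j,s_{j'})\le C\rho_j}}\frac{\omega_j\omega_{j'}}{|x_j-x_{j'}|+h},\tag{4.10}$$

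where $\Gamma_y$ is defined in the same way using the $y_j$. Since $Y$ is bi-Lipschitz, Lemma 4.1 yields

$$\Gamma_y(\mathcal A)\le C\sum_j\omega_j\rho_j\le C\varepsilon.$$

Call a node *good* if $\mathcal M|\nabla e|(s_j)\le c_1$, and *bad* otherwise. We use the pointwise inequality [8]

$$|e(s)-e(s')|\le Cd(s,s')\big(\mathcal M|\nabla e|(s)+\mathcal M|\nabla e|(s')\big).$$

For a small fixed $c_1$, it gives $|x_j-x_{j'}|\ge\frac\lambda2d(s_j,s_{j'})$ for good nodes. Thus $\Gamma_x(\text{good})\le C\varepsilon$, as for $\Gamma_y$.

By the inverse inequality, $\mathcal M|\nabla e|(s_j)\le C\mathcal M|\nabla e|(s)$ for $s\in\operatorname{supp}b_j$. The $L^2$ maximal theorem then gives $\sum_{\rm bad}\omega_j\le CE^2$. Consequently,

$$\Gamma_x(\text{bad})\le CE^4/h\le C\Lambda\varepsilon.$$

Applying (4.10) separately to the good and bad nodes proves (4.8).

For $j,j'\in\mathcal I$ with $d(s_j,s_{j'})\ge Ch^{1/2}$, we have $|x_j-x_{j'}|\ge c\,d(s_j,s_{j'})$. For fixed $j$, the remaining nodes $j'$ have total weight at most $Ch$. Hence

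$$\sum_{j'\in\mathcal I}\frac{\omega_{j'}}{|x_j-x_{j'}|+h}\le C\qquad(j\in\mathcal I).$$

It follows that $\Gamma_x(\mathcal I\cap\text{bad})\le CE^2$, which proves (4.9). ∎

### The correction to the energy

The factor $\Lambda^{1/2}$ in (4.8) would prevent the induction from closing. We remove it as follows.

Let $\ell_1,\dots,\ell_M$ be the powers of two in $[h^{4/9},h^{2/5}]$, so that $M\ge c|\log h|$. Write $P_i=P_{\ell_i}$ and, for $\psi\in S_\sigma$,

$$\xi_{ij}(\psi)=(\psi-P_i\psi)(s_j).$$

Then

$$\sum_{i=1}^M\ell_i^{-2}\sum_j\omega_j|\xi_{ij}(\psi)|^2\le C\|\nabla\psi\|_0^2.\tag{4.11}$$

To see this, we may assume that $\psi$ has zero mean. The inner sum is at most

$$C\|\psi-\Pi P_i\psi\|_0^2\le C\|\psi-P_i\psi\|_0^2+C\sigma^4\ell_i^{-2}\|\nabla\psi\|_0^2.$$

Expand in eigenfunctions and sum the two geometric series to obtain (4.11).

Let $\chi$ be smooth, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Put

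$$\Theta(\xi)=\big(1-\chi(|\xi|/\sqrt h)\big)\xi.$$

With $F_j=\omega_j^{-1}\int_\Sigma Fb_j$, define

$$\mathcal N(F;\psi)=-\frac1M\sum_{i,j}\omega_jF_j\cdot\Theta(\xi_{ij}(\psi)).$$

Primes on $\mathcal N$ denote derivatives in $\psi$. Since $|\Theta''|\le Ch^{-1/2}$ and $\ell_i^2\le h^{4/5}$, (4.11) gives, for all $\psi,\psi_1\in S_\sigma$,

$$\mathcal N(F;0)=0,\quad\mathcal N'(F;0)=0,\quad|\mathcal N''(F;\psi)[\psi_1,\psi_1]|\le Ch^{3/10}\|F\|_{L^\infty}\|\nabla\psi_1\|_0^2.\tag{4.12}$$

This estimate holds for any bounded $F$ and does not use (4.1).

**Lemma 4.4.** *For small $h$ and all $z\in\mathcal V_h$,*

$$\Big|\int_\Sigma F\cdot Jz+\mathcal N'(F;e)Jz-\int_\Sigma F\cdot(I_hz)\circ Y\Big|\le C\varepsilon^{1/2}|z|_h.$$

*Proof.* Write $V=I_hz$. The trace theorem applied to $V\circ\Phi$ gives

$$\|V\circ Y\|_{L^4}+\|V\circ Y\|_{1/2}\le C|z|_h.\tag{4.13}$$

Set

$$G_{ij}=\Theta'(\xi_{ij}(e))^TF_j,\qquad H_i=\sum_j\omega_jG_{ij}P_i(\cdot,s_j),\qquad H=\frac1M\sum_iH_i.$$

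Differentiating $\mathcal N$ gives

$$\int_\Sigma F\cdot Jz+\mathcal N'(F;e)Jz=\frac1M\sum_{i,j}\omega_j(F_j-G_{ij})\cdot V(x_j)+\int_\Sigma H\cdot Jz.\tag{4.14}$$

The vectors $G_{ij}$ are bounded, and they vanish unless $|\xi_{ij}(e)|>h^{1/2}$. Let $m_i$ be the total weight of the nodes satisfying this inequality. Chebyshev's inequality, (4.11) and (4.1) give

$$\sum_i\ell_i^{-2}m_i\le C\Lambda,\qquad\text{and hence}\qquad\|H\|_{L^\infty}\le C\Lambda/M.\tag{4.15}$$

Consider the first sum in (4.14), for fixed $i$. The coefficient $F_j-G_{ij}$ vanishes unless $|\xi_{ij}(e)|\le2h^{1/2}$. The nodes satisfying this inequality meet the hypothesis of (4.9) with $Y'=X+P_ie$, because

$$\|\nabla P_ie\|_{L^\infty}\le C\Lambda^{1/2}h^{1/18}.$$

Therefore

$$\sum_j\omega_j(F_j-G_{ij})\cdot V(x_j)=\int_\Sigma\sum_j(F_j-G_{ij})b_j\cdot V\circ Y+O(\varepsilon^{1/2}|z|_h).$$

Here $\sum_jF_jb_j=F+O(\sigma)$, and

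$$\Big\|\sum_jG_{ij}b_j\Big\|_{L^{4/3}}\le Cm_i^{3/4}\le C\Lambda h^{3/5}\le Ch^{1/2}$$

for small $h$. By (4.13), the first sum in (4.14) equals $\int_\Sigma F\cdot V\circ Y+O(\varepsilon^{1/2}|z|_h)$.

For the last term in (4.14), (4.2) and (4.13) give

$$\Big|\int_\Sigma H_i\cdot V\circ Y\Big|\le Cm_i\|P_i(V\circ Y)\|_{L^\infty}\le C\Lambda\ell_i^{3/2}|z|_h\le Ch^{1/2}|z|_h.$$

Finally, by (4.8) and (4.15),

$$\Big|\int_\Sigma H\cdot(Jz-V\circ Y)\Big|\le C\Lambda^{3/2}M^{-1}\varepsilon^{1/2}|z|_h.$$

Since $M\ge\Lambda^{3/2}$ for small $h$, the lemma follows. ∎

### The spatial error

**Theorem 4.1.** *There are $h_0,\tau_0>0$ such that, for $h<h_0$ and $\tau<\tau_0$,*

$$\max_n\|X_h^n-\Pi X^n\|_1^2+\sum_{n=1}^N\tau\|I_hu_h^n-u^n\|_{L^6(\Omega)}^2\le Ch.$$

*Proof.* Write $E_n=\|e^n\|_1$, and let $\bar e^n$ be the mean of $e^n$. For $\psi\in S_\sigma$ define

$$\mathcal B^n(\psi)=\mathcal W_\sigma(\Pi X^n+\psi)-\mathcal W_\sigma(\Pi X^n)-\mathcal W_\sigma'(\Pi X^n)\psi,$$

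$$\mathcal R^n(\psi)=\mathcal W_\sigma'(\Pi X^n)\psi-\mathcal W'(X^n)\psi .$$

By (2.1), $\mathcal B^n$ is uniformly convex with respect to $\|\nabla\psi\|_0$, and is comparable to $\|\nabla\psi\|_0^2$. Its integral remainder formula and (3.3) give

$$|\mathcal B^{n+1}(\psi)-\mathcal B^n(\psi)|\le C\tau\|\psi\|_1^2.$$

Both $X^n$ and $D_\tau X^{n+1}$ are bounded in $C^2$. Comparing the first and second variations of $\mathcal W_\sigma$ and $\mathcal W$ on each triangle therefore gives

$$|\mathcal R^n(\psi)|+|D_\tau\mathcal R^{n+1}(\psi)|\le C\sigma\|\psi\|_1 .$$

Also, $\|D_\tau F^{n+1}\|_{L^\infty}\le C$ by (3.3).

Define the corrected relative energy

$$\mathcal E^n=\mathcal B^n(e^n)+\mathcal R^n(e^n)+\tfrac12|\bar e^n|^2+\mathcal N(F^n;e^n)+h .$$

By (4.12), it is comparable to $E_n^2+h$ for small $h$, without any use of (4.1).

Put $\mathcal L\psi=\mathcal W_\sigma'(X_h^{n+1})\psi+\int_\Sigma F^{n+1}\cdot\psi$. Then

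$$\mathcal L=(\mathcal B^{n+1})'(e^{n+1})+\mathcal R^{n+1},\qquad|\mathcal L\psi|\le C(E_{n+1}+h)\|\psi\|_1.$$

To estimate $\mathcal E^{n+1}-\mathcal E^n$, expand $\mathcal B^{n+1}$ at $e^{n+1}$ and $\mathcal N(F^{n+1};\cdot)$ at $e^n$. Convexity contributes $-c\|\nabla(e^{n+1}-e^n)\|_0^2$. By (4.12), this absorbs the Taylor remainder of $\mathcal N$, whatever the size of $\tau$. Hence

$$D_\tau\mathcal E^{n+1}\le\big(\mathcal L+\mathcal N'(F^{n+1};e^n)\big)D_\tau e^{n+1}+\bar e^{n+1}\cdot D_\tau\bar e^{n+1}+C(E_n^2+h).\tag{4.16}$$

Now assume (4.1) up to step $n$. Take $v_h$ from Lemma 4.2 and put $w=w^{n+1}=u_h^{n+1}-v_h$. By (2.7) and (3.2),

$$D_\tau e^{n+1}=Jw+\zeta,\qquad\zeta=Jv_h-\Pi U,\qquad\|\zeta\|_1\le C\varepsilon^{1/2}.$$

The terms containing $\zeta$ in (4.16) are at most $C(E_{n+1}^2+E_n^2+h)$.

Testing (2.7) with $w$ gives

$$\mathcal L(Jw)=-|w|_h^2-(\nabla_hv_h,\nabla_hw)+\int_\Sigma F\cdot Jw .$$

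Lemma 4.4 and (4.6) then imply

$$\big(\mathcal L+\mathcal N'(F;e^n)\big)Jw\le-|w|_h^2+C\varepsilon^{1/2}|w|_h .$$

Moreover, (4.8) and (4.13) give

$$\Big|\int_\Sigma Jw\Big|\le C(1+\Lambda h^{1/2})|w|_h\le C|w|_h.$$

Substituting these estimates in (4.16) and using Young's inequality, we obtain

$$D_\tau\mathcal E^{n+1}+\tfrac12|w^{n+1}|_h^2\le C(\mathcal E^n+\mathcal E^{n+1}).$$

Since $\mathcal E^0=h$, Gronwall's inequality gives, for $\tau<\tau_0$,

$$E_{n+1}^2+\sum_{m=1}^{n+1}\tau|w^m|_h^2\le C_*h,$$

where $C_*$ and $\tau_0$ are independent of $\Lambda$. Choose $\Lambda=C_*+1$, and then choose $h_0$ for this $\Lambda$. This closes the induction.

Finally, (4.3) and (4.5) give

$$\|I_hu_h^{n+1}-u^{n+1}\|_{L^6}\le C\big(|w^{n+1}|_h+h^{1/2}\big),$$

which proves the velocity estimate. ∎

The first estimate of Theorem 2.1 follows from Theorems 3.1 and 4.1, together with $\|X^n-\Pi X^n\|_1\le C\sigma$. The second follows from the same theorems by applying (2.4) to $e^n$. ∎

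## 5. Conclusions

The semi-implicit immersed boundary method converges for a closed membrane in three-dimensional Stokes flow, on any time interval on which the solution is smooth and embedded. The theorem covers the standard four-point kernel, markers denser than the fluid grid, and nonlinear energies satisfying (2.1). It requires no modification of the scheme and no coupling of $\tau$ and $h$.

We have not proved the first-order spatial accuracy that computations suggest in weaker norms. The threshold $h_0$ supplied by the proof is very small, because the gain in Lemma 4.4 is logarithmic. Fluid inertia, nonconvex membrane energies and explicit time stepping are not covered.
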